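# Entire curves on projective manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $M$ be a complete Kähler manifold with nonnegative Ricci curvature. By Yau's theorem [Y], bounded holomorphic functions on $M$ are constant. Ni and Tam [N-T1-2] obtained Liouville theorems for plurisubharmonic functions when the bisectional curvature is nonnegative, and asked what remains true under the Ricci condition alone.

On $\mathbb C^n$ such theorems have a geometric explanation: one restricts the function to complex lines. This explanation is now available for noncompact manifolds of positive bisectional curvature, since they are biholomorphic to $\mathbb C^n$ [O1]. The corresponding question for Ricci curvature is whether $M$ contains enough *entire curves*, that is, holomorphic maps $\mathbb C\to M$.

The question is already difficult when $M$ is compact and Ricci-flat. Kobayashi [Ko] asked whether the intrinsic pseudodistance of such a manifold vanishes, and Campana [C] conjectured that it contains a dense entire curve. We prove Campana's conjecture for projective Ricci-flat manifolds, in the stronger form of a Runge theorem.

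**Theorem 3.1.** *Let $X$ be a projective manifold with a Ricci-flat Kähler metric. Then every holomorphic map from a disc to $X$ is a locally uniform limit of entire curves.*

**Theorem 3.2.** *Let $M$ be a connected covering space of a projective manifold which carries a Kähler metric of nonnegative Ricci curvature. Then $M$ contains a dense entire curve. If $M$ is compact and Ricci-flat, the curve can be chosen to avoid any given analytic subset of codimension at least two.*

In particular, every continuous function on $M$ that is constant along entire curves is constant. Our proof uses compactness and projectivity. It does not cover nonprojective hyperkähler manifolds or general noncompact manifolds with nonnegative Ricci curvature.

The earlier constructions of dense entire curves known to us rely on additional geometry. They include elliptic and Kummer surfaces [B-L], [A-F] and rationally connected manifolds [C-W]. For the pseudodistance of hyperkähler manifolds, see [K-L-V]. The recent solution of Kobayashi's ampleness conjecture [O2] shows that every compact Ricci-flat Kähler manifold contains one nonconstant entire curve. Its refinement [Z] shows that the Kobayashi indicatrix is unbounded at every point. Neither result controls where the curve lies.

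From [O2] we take the use of extremal discs, their boundary regularity, and the second variation along a frame that is unitary on the boundary. Disc deformations were used to construct rational curves in [D-G-X] and [L-S-W-Z].

The difficulty here is to enlarge a disc while keeping its inner part almost fixed. This condition contributes a large positive term to the second variation. We overcome it with two estimates that match in size.

* If a disc has area at most $k^2$ and a generic jet of order $k$, then $O(k)$ zeros make a variation invisible to the inner part.
* If $O(k)$ zeros suffice and the holonomy is irreducible, then enlarging an extremal disc costs area at a rate of only $O(k^2)$.

The first estimate is a quantitative Sard theorem in the spirit of Yomdin [Yo]. It uses the finite-dimensional models of arcs of Tougeron [T] and Drinfeld [Dr]. The second uses a function of two points adapted to parallel coupling (compare [Ke]). They are proved in §1 and §2 respectively, and the theorems are deduced in §3.

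## §1 Discs with a generic jet

In §1 and §2, $X\subset\mathbb P^N$ is a simply connected projective manifold of dimension $n\ge2$, with a Ricci-flat Kähler metric of holonomy $SU(n)$ or $Sp(n/2)$. Let $\Omega$ be a holomorphic $n$-form of modulus one on unitary frames. Let $\hat X\subset\mathbb C^{N+1}\setminus0$ be the cone over $X$, and let $F_i$ be homogeneous generators of its ideal.

Write $D_r=\{|\zeta|<r\}$, $D=D_1$ and $d\lambda=dx\,dy/\pi$. The mean over the unit circle is denoted by $\oint$. The area of a disc $g$ is $\int|g'|^2d\lambda$. Fix radii
$$0<\rho_0<\rho<r_1<r_2<r_3<a<1,$$
and put $\Sigma=\{r_1<|\zeta|<r_2\}$. The constants $c,C$ depend only on $X$, its metric and embedding, and these radii. The integer $k$ is chosen last, and its size may depend on all other data.

Let $\mathcal H$ be the Hilbert space of series $\varphi=\sum_{j\ge1}\varphi_j\zeta^j$ with $\|\varphi\|^2=\sum j^2a^{2j}|\varphi_j|^2$. Multiplication is continuous on $\mathcal H$. Let $\Phi=\{\|\varphi-\zeta\|\le\sigma\}$. We take $\sigma$ so small that each $\varphi\in\Phi$ is injective with $|\varphi'|\ge\frac12$ on $D_{r_3}$, and moves points of $\bar D_a$ by less than one tenth of the smallest gap between $\rho_0,\rho,\dots,a,1$.

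Fix a map $f_0$ into $X$ which is holomorphic near $\bar D$. Choose a lift $Z_0$ to $\hat X$ and a holomorphic covector $\ell(\zeta)$ with $\ell(Z_0)=1$. Put
$$X_\zeta=\{Z\in\hat X:\ell(\zeta)Z=1\}.$$
Along $Z_0$, choose a holomorphic frame of $TX_\zeta$ and a holomorphic complement. The implicit function theorem then gives coordinates $t\mapsto Z_0(\zeta,t)$ on $X_\zeta$, and retractions onto $X_\zeta$ near $Z_0(\zeta)$. Both depend holomorphically on $\zeta$.

Choose a linear map $L:\mathbb C^{N+1}\to\mathbb C^n$ of norm at most one which gives coordinates on $X_0$ over a small neighborhood $U$ of $f_0(0)$. For a disc $g$ with $g(0)\in U$ and any lift $G$, define
$$Z(g)=G/\ell(G),\qquad j(g)=LZ(g)\bmod\zeta^k\ \in\mathbb C^{nk}.$$
Here $Z(g)$ is a germ at $0$. Its derivative along a holomorphic section $W$ of $g^*TX$ is denoted by $\dot Z(W)$. For a power series $Y$, put
$$|Y|_m^2=\sum_{j<m}|Y_j|^2\rho^{2j}.$$
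Multiplication by a holomorphic function has norm at most its supremum on $D_\rho$.

We use two standard facts, on discs of fixed radii.

**(F1)** Suppose $u\le B$ is subharmonic and $\sup u\ge-B$ on a smaller disc. Then its Riesz mass in smaller discs is at most $CB$. In any fixed compact interval of radii, nine tenths of the circles satisfy $u\ge-CB$ everywhere. If $u=\log|h|$ with $h$ holomorphic, the monic polynomial of the zeros inside such a circle lies between $e^{-CB}$ and $e^{CB}$ in modulus on it. These statements follow from Jensen's formula and Cartan's lemma.

**(F2)** A disc of area at most $k^2$ has a *normalized lift* $G$, for which $\log|G|\le0$ is the Green potential of a measure of mass at most $Ck^2$. Thus (F1) applies to $\log|G|$ with $B=Ck^2$.

A quantity is called *negligible* if it is bounded by $e^{Ck^2-cm}$, with $c,C$ independent of $m$. We take $m=C_0k^2$, where $C_0$ is so large that the finitely many negligible quantities below are smaller than each $e^{-Ck^2}$ with which they are compared.

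The first lemma shows that it is enough to control $m$ Taylor coefficients.

**Lemma 1.1.** *Let $f:D\to X$ have area at most $k^2$, let $f(0)\in U$, and let $\varphi\in\Phi$. Suppose $|Z(f\circ\varphi)-Z_0|_m^2\le1/k$. Then there is a holomorphic map $\tilde f:D\to X$ such that $\sup_{\bar D_{\rho_0}}d(\tilde f\circ\varphi,f_0)$ is bounded by a quantity tending to zero as $k\to\infty$.*

*Proof.* Put $t_j=\rho_0+j(\rho-\rho_0)/5$. The Taylor polynomial of $Z(f\circ\varphi)$ of degree less than $m$ tends to $Z_0$ on $D_{t_4}$. Retract it to $X_\zeta$ and compose with $\varphi^{-1}$. This gives $P:D_{t_3}\to\hat X$ with $P\circ\varphi\to Z_0$ on $\bar D_{\rho_0}$.

Let $G$ be the normalized lift of $f$, and put $u=(\ell\circ\varphi^{-1})(G)$. Then $E=G-uP$ is bounded on $D_{t_3}$ and vanishes to order $m$. It is therefore negligible on $D_{t_2}$. By (F2), $\sup_{D_{t_1}}|u|\ge e^{-Ck^2}$.

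Choose $N-n$ generators $F=(F_i)$ that cut out $\hat X$ near $Z_0(0)$. Choose a square block $\mathsf D$ of their Jacobian whose determinant $J$ is nonzero there. The polynomial $J$ is homogeneous of positive degree. Put $\Theta=uJ(uP)^2$. By (F1) there is $t\in(t_1,t_2)$ such that $u$, $J(uP)$, and hence $J(G)$, have modulus at least $e^{-Ck^2}$ on $|\zeta|=t$.

Write $J(G)=BJ_1$, where $B$ is the Blaschke product of the zeros in $D_t$. Then $|J_1|\le C$, and $|B|\ge e^{-Ck^2}$ for $t\le|\zeta|<1$. Let $y$ be the Hermite interpolant of $-E/J_1^2$ at the zeros of $\Theta$ in $D_t$. By (F1) and Hermite's integral formula, $y$ is negligible on $D$. The map $G_1=G+J_1^2y$ satisfies
$$G_1=uP+\Theta v_1\ \text{ on }\bar D_t,\qquad G_1=G+J(G)^2v_2\ \text{ on }D\setminus D_t,$$
where $v_1$ and $v_2$ are holomorphic and negligible. In both regions, Taylor's formula shows that $v_0=F(G_1)/J(G_1)^2$ is holomorphic and negligible.

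Put $\tilde G=G_1+J(G_1)\operatorname{adj}\mathsf D(G_1)\,v$, where the correction is added to the coordinates belonging to $\mathsf D$. Then
$$F(\tilde G)=J(G_1)^2\,\big(v_0+v+O(|v|^2)\big).$$
The contraction principle in $H^\infty(D)$ gives a negligible $v$ with $F(\tilde G)=0$.

Since $u$ divides $J(uP)$, the difference $\tilde G/u-P$ is holomorphic and negligible on $D_t$. In particular $\tilde G/u$ lies in $\hat X$ near $\zeta=0$. By the identity theorem, $\tilde G$ defines a holomorphic map $\tilde f:D\to X$. It has the required property because $\varphi(\bar D_{\rho_0})\subset D_t$. ∎

**Proposition 1.1.** *For large $k$ there is a set $\mathcal B_k\subset\mathbb C^{nk}$ of volume at most $e^{-k^2}$ with the following property. Let $g:D_{r_3}\to X$ have area at most $k^2$, and suppose*
$$g(0)\in U,\qquad |Z(g)-Z_0|_m\le1,\qquad j(g)\notin\mathcal B_k.$$
*Then there is a monic polynomial $\beta$ of degree at most $Ck$, with zeros in $D_{(\rho+r_1)/2}$, such that*
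$$|\dot Z(W)|_m\le e^{Ck}\|W\|_{L^2(\Sigma)}\tag{1.1}$$
*for every holomorphic section $W$ of $g^*TX$ divisible by $\zeta^k\beta$.*

*Proof.* **Step 1: an algebraic model.** For $Y\in\Lambda^2\mathbb C^{N+1}$, put
$$\mathsf A(G)Y=\big(G\wedge Y,\ (\iota_{dF_i(G)}Y)_i\big).$$
For $G\in\hat X$, the kernel of $\mathsf A(G)$ is $G\wedge T_G\hat X$. We identify it with $T_{[G]}X$. The length of the vector represented by $Y$ is comparable to $|Y|/|G|^2$, and $\dot Z=\iota_\ell Y/\ell(G)^2$. In particular $\mathsf A$ has constant rank on $\hat X$.

Let $G^*$ be the normalized lift of $g$, and fix $r''\in(r_2,r_3)$. There is a minor $J$ of $\mathsf A$, of order equal to this rank, such that (F1) applies to $\log|J(G^*)|$ with $B=Ck^2$. Choose $r'$ in the middle third of $(r_2,r'')$ with $|J(G^*)|\ge e^{-Ck^2}$ on $|\zeta|=r'$. Let $q$ be the monic polynomial of the zeros of $J(G^*)$ in $D_{r'}$. Its degree $l$ is at most $Ck^2$.

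Let $G$ be the polynomial of degree less than $m+2l$ with $G\equiv G^*\pmod{q^2\zeta^m}$. By Hermite's formula, $G-G^*$ is negligible on $D_{r''}$. With $Z=Z(g)\bmod\zeta^m$, the triple $x=(q,G,Z)$ satisfies
$$F_i(G)\equiv0\pmod{q^2\zeta^m},\qquad \ell(G)Z\equiv G\pmod{\zeta^m}.\tag{1.2}$$

Next we choose a weight. Divide $\Sigma$ into $k$ concentric annuli of equal width, and each of these into $k$ equal sectors. Put $u=\log|G^*|$. Integration of the inequality $\log(1+t/|\zeta-z|)\le t/|\zeta-z|$ gives
$$\int_\Sigma\Big(\sup_{|z-\zeta|\le C/k}u(z)-u(\zeta)\Big)d\lambda\le Ck.$$
Hence one of the annuli, say $\Sigma'$, has two properties: the integrand has mean at most $Ck$ on it, and it contains a circle on which $u\ge-Ck^2$.

On each sector of $\Sigma'$, let $\psi$ be the least multiple of $k$ that is at least the supremum of $u$ on that sector. Put $\psi=0$ elsewhere. Then
$$u\le\psi,\qquad -Ck^2\le\psi\le0,\qquad \operatorname{mean}_{\Sigma'}(\psi-u)\le Ck.\tag{1.3}$$
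There are at most $(Ck)^{Ck}$ possible pairs $(l,\psi)$. The norm $\|G\|_\psi^2=\int_{D_{r''}}|G|^2e^{-2\psi}d\lambda$ satisfies $\|G\|_\psi\le2$.

Let $\mathcal E$ be the space of pairs $(Y,\xi)$, where $Y$ is a $\Lambda^2\mathbb C^{N+1}$-valued polynomial of degree at most $2(m+2l)$, and $\xi$ is a $\mathbb C^{N+1}$-valued series modulo $\zeta^{m-k}$. Give it the norm
$$\|(Y,\xi)\|=\int_{D_{r''}}|Y|e^{-2\psi}d\lambda+|\xi|_{m-k}.$$
Let $\mathcal E_x$ be the subspace defined by
$$\mathsf A(G)Y\equiv0\pmod{q\zeta^{m-k}},\qquad \ell(G)^2\xi\equiv\iota_\ell Y\pmod{\zeta^{m-k}}.\tag{1.4}$$
For a number $\Gamma$ to be chosen, call $x$ *degenerate* if there is a covector $\eta$ on $\mathbb C^n$, with $\max_i|\eta_i|=1$ and some $\eta_i=1$, such that
$$|\eta(L\xi(0))|\le e^{-\Gamma}\|(Y,\xi)\|\quad\text{on }\mathcal E_x.$$

**Step 2: degenerate jets have small volume.** In this step the constants may depend on $C_0$. Fix $l$, $\psi$ and the index $i$ with $\eta_i=1$.

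If $x$ is degenerate, the Hahn–Banach theorem gives $\alpha\in\mathcal E^*$ with $\|\alpha\|\le e^{-\Gamma}$ and
$$\eta(L\xi(0))=\alpha(Y,\xi)\quad\text{on }\mathcal E_x.\tag{1.5}$$
Introduce the quotients in (1.2) as unknowns. Write (1.4) as a linear system in $Y$, $\xi$ and the quotient by $q\zeta^{m-k}$. Express (1.5) by Lagrange multipliers for this system. Then (1.2) and (1.5) become polynomial equations of bounded degree in at most $Ck^2$ unknowns.

We also impose two Zariski open conditions: $\ell(G)(0)\ne0$, and $L$ is injective on $T_{Z(0)}X_0$. Project the solution set to the variables $(G,Z,\eta,\alpha)$, and let $\mathcal Y$ be the Zariski closure of the image. By the Bézout inequality [H], the sum of the degrees of its components is at most $C^{k^2}$.

On this space use the Hermitian norm formed from $\|G\|_\psi$, $|Z|_m$, $|\eta|$, and a Hermitian norm within a factor $Ck$ of $e^\Gamma\|\alpha\|$. The last one exists by John's theorem. The points that come from degenerate discs lie in a ball $\mathbf B$ of bounded radius centered at $(0,Z_0,0,0)$. Let $\pi(G,Z,\eta,\alpha)=LZ\bmod\zeta^k$.

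Consider a generic point of a component of $\mathcal Y$ in $2\mathbf B$. Every tangent vector there lifts to a solution of the linearized equations. Let $W$ and $\xi$ be the $G$- and $Z$-components of a unit tangent vector. Differentiation of (1.2) gives $dF_i(G)W\equiv0\pmod{q\zeta^m}$. Thus $Y=G\wedge W$ and $\xi$ satisfy (1.4) with $m$ in place of $m-k$. By the Schwarz inequality, $\int|Y|e^{-2\psi}d\lambda+|\xi|_m\le C$.

Suppose that $L\xi\equiv0\pmod{\zeta^j}$, where $0\le j<k$. The second open condition gives $\xi\equiv0\pmod{\zeta^j}$. The identity $\ell(G)Y=G\wedge\iota_\ell Y$ then gives $Y\equiv0\pmod{\zeta^j}$. Hence $\zeta^{-j}(Y,\xi)$ belongs to $\mathcal E_x$ and has norm at most $C^k$. By (1.5), the next coefficient satisfies
$$|L\xi_j|\le C^k,\qquad |\eta(L\xi_j)|\le C^ke^{-\Gamma}.$$
Decompose the tangent space orthogonally according to the order of vanishing of $L\xi$. In this decomposition $d\pi$ is block triangular, with $k$ diagonal blocks. Since $|\eta|\ge1$, we obtain
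$$\det(d\pi\,d\pi^*)\le C^{k^2}e^{-2\Gamma k}.\tag{1.6}$$

Let $\mathcal Y_0$ be a component of dimension $p$ on which $\pi$ is dominant. The other components have images of measure zero. Write $\omega_p$ for the volume of the unit ball of $\mathbb C^p$. Then
$$\operatorname{vol}(\mathcal Y_0\cap2\mathbf B)\le C^p\omega_p\deg\mathcal Y_0.$$
By Lelong's inequality, almost every fiber of $\pi$ that meets $\mathcal Y_0\cap\mathbf B$ has volume at least $\omega_{p-nk}$ in $2\mathbf B$. The coarea formula and (1.6) therefore give
$$\operatorname{vol}\pi(\mathcal Y\cap\bar{\mathbf B})\le C^{k^2}e^{-2\Gamma k}.$$
Let $\mathcal B_k$ be the union of these images over all $(l,\psi,i)$. If $\Gamma=C'k$ with $C'$ large, its volume is at most $e^{-k^2}$.

**Step 3: sections with a large determinant.** Suppose $j(g)\notin\mathcal B_k$. Then $x$ is not degenerate. By duality there are $n$ elements $(Y_i,\xi_i)$ in the unit ball of $\mathcal E_x$ with $|\det(L\xi_i(0))|\ge e^{-Ck}$.

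On $\bar D_{r'}$ the $Y_i$ are bounded by $C$, and $\mathsf A(G^*)Y_i$ is divisible by $q\zeta^{m-k}$. Invert the block of $\mathsf A(G^*)$ whose determinant is $J(G^*)$. This gives holomorphic $Y_i^*$ with $\mathsf A(G^*)Y_i^*=0$ and $Y_i^*\equiv Y_i\pmod{\zeta^{m-k}}$. The difference $Y_i^*-Y_i$ is at most $e^{Ck^2}$ on $|\zeta|=r'$, with $C$ independent of $m$. It is therefore negligible on $D_{r_2}$.

The $Y_i^*$ represent holomorphic sections $W_i$ of $g^*TX$ on $D_{r_2}$. Put $h=\Omega(W_1,\dots,W_n)$. By (1.3) and (1.4),
$$|\dot Z(W_i)|_{m-k}\le1,\qquad \operatorname{mean}_{\Sigma'}\log^+|W_i|\le Ck,\qquad |h(0)|\ge e^{-Ck}.$$
Apply the Poisson inequality on the circles of $\Sigma'$. It gives $|h|\le e^{Ck}$ on each fixed compact subdisc of $D_{r_1}$. Let $\beta$ be the monic polynomial of the zeros of $h$ in $D_{(\rho+r_1)/2}$. Jensen's formula and Harnack's inequality give $\deg\beta\le Ck$ and $|\beta/h|\le e^{Ck}$ on $D_\rho$.

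Now let $W=\zeta^k\beta W_0$. Cramer's rule gives $hW_0=\sum a_iW_i$, where $a_i$ is obtained from $h$ by replacing $W_i$ with $W_0$. The same Poisson inequality gives
$$\sup_{D_\rho}|a_i|\le e^{Ck}\|W_0\|_{L^2(\Sigma)}\le e^{C''k}\|W\|_{L^2(\Sigma)}.$$
Since $\dot Z(W)=\zeta^k(\beta/h)\sum a_i\dot Z(W_i)$, this proves (1.1). ∎

**Corollary 1.1.** *There is an integer $C_1$ with the following property. Suppose $f:D\to X$ has area at most $k^2$, $\varphi\in\Phi$, and $g=f\circ\varphi$ satisfies the hypotheses of Proposition 1.1. Then there is a Blaschke product $b$ of degree at most $C_1k$, divisible by $\zeta^k$ and with zeros in $D_{r_2}$, such that*
$$|\dot Z(W\circ\varphi)|_m\le e^{-k}\|W\|_{L^2(D)}\tag{1.7}$$
*for every holomorphic section $W$ of $f^*TX$ divisible by $b$.*

*Proof.* Let $b$ vanish at the images under $\varphi$ of the zeros of $\zeta^k\beta$, and to an additional order $k'$ at $0$. Apply (1.1) to $\varphi^{-k'}\,(W\circ\varphi)$. We gain the factor $(\sup_{D_\rho}|\varphi|/\inf_\Sigma|\varphi|)^{k'}\le e^{-ck'}$. It suffices to take $k'$ to be a large multiple of $k$. ∎

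## §2 Extremal discs

We begin with the only consequence of irreducible holonomy that we need.

**Lemma 2.1.** *There are $\chi\in C^\infty(X\times X)$ and $\tau,\gamma>0$ with the following property. Let $v\in T_x^{1,0}X$ satisfy $|v|\le\tau$ and $R(v,\bar v)=0$. Let $y=\exp_x(v+\bar v)$, and let $P$ be parallel transport along this geodesic. Then, for any unitary frame $e_i$ at $x$,*
$$\sum_i\partial\bar\partial\chi\big((e_i,Pe_i),\overline{(e_i,Pe_i)}\big)\le-\gamma|v|^4.$$

*Proof.* Regard the quartic form $Q(w)=|R(w,Jw)|^2$ on the real tangent bundle as a symmetric tensor. It is not identically zero, since $X$ is not flat. The holonomy group is transitive on the unit sphere. Hence the $L^2$ projection of $Q$ to parallel tensors is $\gamma_0|w|^4$ with $\gamma_0>0$. We can therefore solve $\Delta\tilde\chi=Q-\gamma_0|w|^4$ for a quartic form $\tilde\chi$, where $\Delta$ is the connection Laplacian. Near the diagonal put $\chi(x,y)=\tilde\chi_x(\exp_x^{-1}y)$, and extend $\chi$ smoothly.

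Let $y=\exp_xw$. For a real unit vector $e$, put $x(t)=\exp_x te$ and $y(t)=\exp_y tPe$. Express $w(t)=\exp_{x(t)}^{-1}y(t)$ in a parallel frame along $x(t)$. To first order in $w$, it is the Jacobi field with initial value $w$ and zero initial derivative. Thus
$$w'(0)=O(|w|^2),\qquad w''(0)=-R(w,e)e+O(|w|^2).$$
Sum $\frac{d^2}{dt^2}\chi(x(t),y(t))|_{t=0}$ over an orthonormal basis. Since $\mathrm{Ric}=0$, the result is
$$Q(w)-\gamma_0|w|^4+O(|w|^5).$$
This sum is a fixed positive multiple of the expression in the lemma, and $Q(v+\bar v)=0$. ∎

We now define the variational problem. Let $\varepsilon,s>0$ be small, and put
$$d=C_1k,\qquad \delta=\varepsilon^3/d,\qquad \varphi_0=(1-2s)\zeta.$$
Let $\nu_0$ be normalized area measure on $S=\{e^{-\delta}<|\zeta|<1\}$, and let $S'=\{e^{-2\delta/3}<|\zeta|<e^{-\delta/3}\}$. Put
$$\nu=\frac\varepsilon\delta\,\nu_0+\frac1k\,\lambda.$$
Let $w$ be the radial function with $w=1$ on $\partial D$ and $w_{\zeta\bar\zeta}\,d\lambda=-d\nu$. It decreases with $|\zeta|$, and $1\le w\le2$. Moreover $w_\zeta=-\mu\bar\zeta$, where $\mu=\nu(D_{|\zeta|})/|\zeta|^2=k^{-1}+\mu_0$ and
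$$0\le\mu_0\,d\lambda\le C\varepsilon\,d\nu_0,\qquad \mu_0\,d\lambda\ge c\varepsilon\,d\nu_0\ \text{ on }S'.\tag{2.1}$$
Define
$$\begin{aligned}\mathcal J(f,\varphi)={}&\int_Dw|f'|^2d\lambda+\frac{\varepsilon^2}\delta\int_{S'}\chi\big(f(\zeta),f(e^{i\delta}\zeta)\big)\,d\nu_0\\&+k^3|Z(f\circ\varphi)-Z_0|_m^2+\frac\kappa{\delta^2}\|\varphi-\varphi_0\|.\end{aligned}$$
The constant $\kappa>0$ depends only on $X$ and the radii, and is fixed in (2.8) below. Once $\varepsilon$ is chosen, we require
$$4s<\sigma,\qquad 2s\kappa C_1^2\varepsilon^{-6}\le\tfrac12.\tag{2.2}$$
These conditions do not involve $k$ or $f_0$.

Consider the discs $[Z_0(\zeta,t(\zeta))]$, where $t$ is a polynomial of degree less than $k$ with coefficients at most $k^{-4}$. The map from $t$ to the jet $j$ of this disc is injective and block triangular. Its image has volume at least $e^{-O(k\log k)}$.

Since $K_X$ is trivial, the rational curves of $X$ lie in a countable union of proper subvarieties. For large $k$ we can therefore choose one of these discs, $f_1$, such that $j(f_1)\notin\mathcal B_k$ and no rational curve passes through $f_1(0)$.

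We minimize $\mathcal J$ over pairs with $\varphi\in\Phi$ and $f:D\to X$ holomorphic of finite area, subject to the constraint that $f\circ\varphi$ and $f_1$ agree modulo $\zeta^k$.

**Lemma 2.2.** *For large $k$ a minimizer $(f,\varphi)$ exists. It satisfies*
$$\int_D|f'|^2d\lambda\le k^2,\qquad |Z(f\circ\varphi)-Z_0|_m^2\le1/k,\qquad \|\varphi-\varphi_0\|\le2s.\tag{2.3}$$
*Moreover, $f$ is continuous on $\bar D$, and $\int_{t<|\zeta|<1}|f'|^2d\lambda=O(1-t)$ as $t\to1$.*

*Proof.* The $\chi$-term is $O(k)$ for every pair. Also
$$\mathcal J(f_1,\zeta)=2sa\kappa\delta^{-2}+O(k)\le k^2/2+O(k).$$
This gives (2.3) along a minimizing sequence.

By Gromov compactness [M-S], a subsequence of the discs converges off a finite set to a holomorphic disc. No bubble forms at $0$, since the bubble tree would contain a rational curve through $f_1(0)$. Pass also to a weak limit of the $\varphi$. The constraint and the Taylor coefficients pass to the limit, as does the $\chi$-term by bounded convergence. The other two terms are lower semicontinuous. Thus the minimum is attained.

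Compare $(f,\varphi)$ with $(f(t\zeta),\varphi/t)$ for $t$ close to $1$. The composition $f\circ\varphi$ is unchanged. The first term of $\mathcal J$ decreases by at least the area of $f$ on $t<|\zeta|<1$. The remaining terms change by $O(1-t)$. This proves the area estimate.

The mean value inequality for holomorphic curves of small area [M-S, Lemma 4.3.1] now gives $|f'|=O((1-|\zeta|)^{-1/2})$. Hence $f$ is continuous on $\bar D$. ∎

By [F, Theorem 1.2], the graph of a holomorphic disc that is continuous on $\bar D$ has a neighborhood in $\mathbb C\times X$ that is fiberwise biholomorphic to an open subset of $\mathbb C\times\mathbb C^n$. In these coordinates write $f$ as $x_0(\zeta)$. Lemma 2.2 shows that $x_0$ belongs to the algebra $\mathcal O^1$ of holomorphic functions with derivative in the Hardy space $H^2$. Each $y\in(\mathcal O^1)^n$ gives a holomorphic family $x_0+ty$, and hence a section $W$ of $f^*TX$.

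The metric along $f|_{\partial D}$ is a positive matrix function of class $W^{1,2}$. Such a function has a factorization $T^*T$, where $T$ and $T^{-1}$ have entries in $\mathcal O^1$ [C-G]. Hence $f^*TX$ has a holomorphic frame $V=(V_1,\dots,V_n)$ of class $\mathcal O^1$ that is unitary on $\partial D$. Let $H$ be its Gram matrix. The function $\Omega(V)$ has no zeros and has modulus one on $\partial D$, so it is constant. Therefore
$$\det H=1,\qquad \operatorname{tr}H\ge n.$$
Write $\zeta f'=V\mathbf c$, with $\mathbf c\in(H^2)^n$.

For a holomorphic family with derivative $W$, the Kähler condition gives
$$\partial_t|f'|^2=\partial_\zeta\langle W,f'\rangle,\qquad \partial_t\partial_{\bar t}|f'|^2=\partial_\zeta\partial_{\bar\zeta}|W|^2.$$
By Green's formula, the derivative $\partial_t$ of the first two terms of $\mathcal J$ is
$$\Lambda(W)=\oint\langle W,\zeta f'\rangle+\int_D\mu\langle W,\zeta f'\rangle\,d\lambda+\Xi(W),\qquad |\Xi(W)|\le\frac{C\varepsilon^2}\delta\int_{S'}|W|\,d\nu_0.\tag{2.4}$$
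The derivative $\partial_t\partial_{\bar t}$ of the first term is
$$\tfrac12\oint\partial_r|W|^2+\nu(D)\oint|W|^2-\int_D|W|^2d\nu.\tag{2.5}$$

In the next proposition, $o(1)$ denotes a quantity bounded by a function of $\varepsilon$ that tends to zero with $\varepsilon$ and depends only on $X$ and the radii.

**Proposition 2.1.** *Let $k$ be large, and let $(f,\varphi)$ be a minimizer with $\varphi\ne\varphi_0$. Put $e=(\varphi-\varphi_0)/\|\varphi-\varphi_0\|$. Then $|\langle\varphi^j,e\rangle|=o(1)$, uniformly in $j\ge1$.*

*Proof.* **Step 1: the second variation.** Let $b$ be given by Corollary 1.1. The variations $W=bV_i$, with $\varphi$ fixed, preserve the constraint.

Since $\det H=1$, we have $\partial_r\operatorname{tr}H=\operatorname{tr}((\mathrm{Id}-H^{-1})\partial_rH)$. This tends to zero in $L^1$ at the boundary. Hence
$$\tfrac12\oint\partial_r(|b|^2\operatorname{tr}H)=n\deg b.$$
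Let $I(\zeta)$ be the sum over $i$ of the Levi form of $\chi$ on the vectors $(bV_i(\zeta),bV_i(e^{i\delta}\zeta))$. By (1.7), the third term of $\mathcal J$ contributes at most $\frac1{2k}\int|b|^2\operatorname{tr}H\,d\lambda$ to the sum of the second variations. Minimality and (2.5) give
$$\frac\varepsilon\delta\int(|b|^2\operatorname{tr}H-n)\,d\nu_0+\frac1{2k}\int_D|b|^2\operatorname{tr}H\,d\lambda\le2nd+\frac{\varepsilon^2}\delta\int_{S'}I\,d\nu_0.$$
On $S$ we have $|b'|\le Cd$ and $|b|\ge1-C\varepsilon^3$. Also $d=\varepsilon^3/\delta$, and $\int_{S'}|I|\,d\nu_0\le C\int\operatorname{tr}H\,d\nu_0$. It follows that
$$\int(\operatorname{tr}H-n)\,d\nu_0\le C\varepsilon,\qquad \int_D|b|^2\operatorname{tr}H\,d\lambda\le\frac{Ck}\delta,\qquad \int_{S'}I\,d\nu_0\ge-C\varepsilon.\tag{2.6}$$

**Step 2: reparametrizations.** For every polynomial $h$,
$$\Lambda(h\zeta f')=\frac\kappa{2\delta^2}\langle\varphi\,h(\varphi),e\rangle.\tag{2.7}$$
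To see this, approximate the coordinates of $h\zeta f'$ in $H^2$ by Taylor polynomials $y$ of degree at least $m$. Vary $f$ by $x_0+ty$, and vary $\varphi$ by $\varphi-t\varphi h(\varphi)$. The first $m$ coefficients of $f\circ\varphi$ change by $O(t^2)$. A polynomial correction of size $O(t^2)$ restores the constraint. The vanishing of the first variation, and the continuity of $\Lambda$ on $H^2$, give (2.7).

Let $\mathcal P$ denote harmonic extension. Define $\theta\in L^1(\partial D)$, $\theta\ge0$, by
$$\oint p\,\theta=\int_D\mathcal P[p]\,\mu|\zeta f'|^2d\lambda.$$
Put $\mathcal F=\oint(|\mathbf c|^2+\theta)$. By (2.1) and (2.4),
$$|\Xi(h\zeta f')|\le C\varepsilon^{3/2}\delta^{-1}\mathcal F^{1/2}\|h\|_2.$$
If $h(0)$ is real, the Schwarz integral formula gives $\|\varphi h(\varphi)\|\le C_2\oint|\operatorname{Re}h|$. Fix $\kappa=\tau^2/C_2$.

The case $h=1$ of (2.7) gives $\mathcal F\le C\delta^{-2}$. Now take real parts in (2.7), and use $\|h\|_2\le\sqrt2\|\operatorname{Re}h\|_2$. By duality there is $v\ge0$ such that
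$$|\mathbf c|^2+\theta\le\tau^2\delta^{-2}+v\quad\text{on }\partial D,\qquad \|v\|_2\le C\varepsilon^{3/2}\delta^{-2}.\tag{2.8}$$
In particular $\|\mathbf c\|_4\le C/\delta$.

**Step 3: $\mathbf c$ is almost constant at scale $\delta$.** Take $W=bVy$, where $y$ is a vector polynomial with $|y|\le1$ on $\bar D$. Keep $\varphi$ fixed. By (1.7), (2.3) and (2.6), the first variation of the third term of $\mathcal J$ tends to zero as $k\to\infty$. The Schwarz inequality gives
$$\int\mu_0|W||\zeta f'|\,d\lambda\le C\varepsilon^{1/2}\delta^{-1},\qquad \frac1k\int|W||f'|\,d\lambda\le C(k/\delta)^{1/2},\qquad |\Xi(W)|\le C\varepsilon^2\delta^{-1}.$$
Since $k\delta\le\varepsilon^3$, the first variation yields
$$\Big|\oint\langle y,\bar b\mathbf c\rangle\Big|\le C\varepsilon^{1/2}\delta^{-1}.$$

Let $P_+$ be the Riesz projection and $P_-=1-P_+$. By the Hahn–Banach theorem, $P_+(\bar b\mathbf c)$ is the Riesz projection of a measure of norm at most $C\varepsilon^{1/2}\delta^{-1}$. Kolmogorov's inequality gives the same bound in $L^{1/2}$, and Riesz's inequality gives the bound $C/\delta$ in $L^4$. By interpolation,
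$$\|P_+(\bar b\mathbf c)\|_2=o(1)/\delta.$$

The function $\mathbf c_1=\mathbf c-bP_+(\bar b\mathbf c)=bP_-(\bar b\mathbf c)$ continues holomorphically across the circle. On $|\zeta|=1+1/d$ we have $|b|\le C$, so the $L^2$ norm of $\mathbf c_1$ there is at most $C\|\mathbf c\|_2$. Hence $\|\mathbf c_1'\|_2\le Cd/\delta$.

Put $\mathcal Q=\{|\operatorname{Re}z|<3,\ 0<\operatorname{Im}z<1\}$. Since $d\delta=\varepsilon^3$, we conclude that
$$\oint\delta^2\,|\mathbf c(e^{i\vartheta+i\delta z})-\mathbf c(e^{i\vartheta})|^2=o(1),\quad\text{uniformly for }z\in\mathcal Q.\tag{2.9}$$

**Step 4: $\delta\mathbf c$ is small.** For each angle $\vartheta$, use the coordinate $\zeta=e^{i\vartheta+i\delta z}$, and write $f^\vartheta(z)=f(\zeta)$. Then $(f^\vartheta)'=V\cdot i\delta\mathbf c$. Let $\mathbf a(\vartheta)$ be the point of the closed ball of radius $\tau$ in $\mathbb C^n$ that is nearest to $i\delta\mathbf c(e^{i\vartheta})$. Put
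$$\Delta(\vartheta)=\int_{\mathcal Q}\big(\operatorname{tr}H-n+|i\delta\mathbf c-\mathbf a(\vartheta)|^2\big).$$
By (2.6), (2.8) and (2.9), $\oint\Delta=o(1)$.

Let $\bar I(\vartheta)$ be the mean of $I$ over $0<\operatorname{Re}z<1$, $\frac13<\operatorname{Im}z<\frac23$. We always have $|\bar I|\le C(1+\Delta)$. We claim that
$$\limsup\big(\bar I+\gamma|\mathbf a|^4\big)\le0\tag{2.10}$$
along any sequence of such data for which $\varepsilon\to0$ and $\Delta\to0$.

Pass to a subsequence along which $\mathbf a$ converges. The holomorphic functions $i\delta\mathbf c$ converge locally uniformly on $\mathcal Q$ to the same constant. On compact subsets $|(f^\vartheta)'|^2\le C\operatorname{tr}H$, and $\operatorname{tr}H\to n$ in $L^1$. Thus no area concentrates, and a subsequence of the maps converges locally smoothly to a holomorphic map $f_\infty$.

The frames are holomorphic and bounded in $L^2$, so a subsequence converges as well. Its limit has $\det H=1$ and $\operatorname{tr}H=n$, and is therefore unitary. A holomorphic unitary frame is parallel. Consequently $f_\infty'=V\mathbf a$ is parallel, horizontal segments map to geodesics, and $R(f_\infty',\overline{f_\infty'})=0$. A subsequence of the functions $b$ converges to a constant of modulus one. Since $\zeta\mapsto e^{i\delta}\zeta$ corresponds to $z\mapsto z+1$, Lemma 2.1 proves (2.10).

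Average over $\vartheta$, using the bound $|\bar I|\le C(1+\Delta)$ where $\Delta$ is not small. The density of $\nu_0$ in the coordinate $z$ is constant up to a factor $1+O(\delta)$. Thus (2.10) and the last inequality in (2.6) give $\gamma\oint|\mathbf a|^4=o(1)$. By (2.8),
$$\oint|\mathbf c|^2=o(1)\,\delta^{-2}.$$

**Step 5: conclusion.** It remains to estimate $\oint\theta=\int\mu|\zeta f'|^2d\lambda$. The term $k^{-1}$ in $\mu$ contributes at most $k=o(1)\delta^{-2}$.

Where $\mathcal P[v]\le\delta^{-2}$, (2.8) gives $|\mathbf c|^2\le C\delta^{-2}$. By (2.1) and (2.6), the term $\mu_0$ contributes at most $C\varepsilon\delta^{-2}$ on this set. The contribution of the remaining set is at most
$$\delta^2\oint v\,\theta\le\delta^2\oint v\,(\tau^2\delta^{-2}+v)=o(1)\,\delta^{-2}.$$
Hence $\mathcal F=o(1)\delta^{-2}$. The proposition follows from (2.7) with $h=\zeta^{j-1}$. ∎

## §3 Approximation by entire curves

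We first show that a disc can be enlarged by a factor that does not depend on the disc.

**Proposition 3.1.** *Let $X$ be as in §1, and let $0<\rho_0<1$. There is $s>0$ with the following property. For every $f_0$ holomorphic near $\bar D$ and every $\eta>0$, there are a map $f$ into $X$ holomorphic near $\bar D$, and a function $\varphi$ univalent near $\bar D_{\rho_0}$, such that*
$$|\varphi(\zeta)|\le(1-s/2)|\zeta|,\qquad d(f(\varphi(\zeta)),f_0(\zeta))<\eta\qquad(|\zeta|\le\rho_0).$$

*Proof.* Choose the remaining radii. They determine $C_0$, $C_1$ and $\kappa$. Let $(f,\varphi)$ be the minimizer of §2, and suppose first that $\varphi\ne\varphi_0$.

Write $e=\sum e_j\zeta^j$. Since $\|e\|=1$, there is $j_0$, depending only on the radii, such that $\sum_{j>j_0}|e_j|\rho_0^{j-1}\le\frac14$. For $j\le j_0$ we have $\|\varphi^j-\zeta^j\|\le Cs$. Proposition 2.1 therefore gives $|e_j|\le o(1)+Cs$.

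Choose $\varepsilon$ small, and then choose $s$ small and satisfying (2.2), so that $|e(\zeta)|\le|\zeta|/2$ on $\bar D_{\rho_0}$. These choices are independent of $f_0$. By (2.3),
$$|\varphi(\zeta)|\le(1-2s)|\zeta|+2s|e(\zeta)|\le(1-s)|\zeta|.$$
The same bound is immediate if $\varphi=\varphi_0$.

For large $k$, Lemma 1.1 gives $\tilde f:D\to X$ with $d(\tilde f\circ\varphi,f_0)<\eta$ on $\bar D_{\rho_0}$. Replace $(\tilde f,\varphi)$ by $(\tilde f(t\zeta),\varphi/t)$, where $t=(1-s)/(1-s/2)$. ∎

**Theorem 3.1.** *Let $X$ be a projective manifold with a Ricci-flat Kähler metric. Then every holomorphic map from a disc to $X$ is a locally uniform limit of entire curves.*

*Proof.* By the decomposition theorem [Be], a finite étale cover of $X$ is the product of a torus and of manifolds as in §1. Discs lift to this cover, and the conclusion is preserved by products. For a torus it follows by lifting to $\mathbb C^q$ and taking Taylor polynomials. We may therefore assume that $X$ is as in §1.

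Let $f_0$ be holomorphic near $\bar D$, and let $\rho'<\rho_0<1$. Apply Proposition 3.1 repeatedly, with the same $\rho_0$ and with errors whose sum is less than $\eta$. We obtain discs $f_p:D\to X$ and univalent maps $\psi_p:D_{\rho_0}\to D$ such that
$$|\psi_p(\zeta)|\le(1-s/2)^p|\zeta|,\qquad d(f_p\circ\psi_p,f_0)<\eta\ \text{ on }D_{\rho_0}.$$

By Koebe's theorem, the maps $\psi_p/\psi_p'(0)$ lie in a compact family of univalent functions. Hence the Taylor polynomial $T_p$ of $\psi_p$, of a sufficiently large degree independent of $p$, has the form $\psi_p\circ\iota_p$ on $\bar D_{\rho'}$, with $\iota_p$ as close to the identity as we wish. The coefficients of $T_p$ tend to zero. For any $R$, the map $f_p\circ T_p$ is therefore defined on $D_R$ when $p$ is large, and it approximates $f_0$ on $\bar D_{\rho'}$.

After rescaling, this shows that every holomorphic disc can be approximated on compact subsets by discs of any larger radius. Repeat the approximation with radii tending to infinity and summable errors. The limit is the required entire curve. ∎

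**Theorem 3.2.** *Let $M$ be a connected covering space of a projective manifold which carries a Kähler metric of nonnegative Ricci curvature. Then $M$ contains a dense entire curve. If $M$ is compact and Ricci-flat, the curve can be chosen to avoid any given analytic subset of codimension at least two.*

*Proof.* By the structure theorem of [C-D-P], the universal cover of $M$ is biholomorphic to $\mathbb C^q\times Y\times Y'$. Here $Y$ is compact and Ricci-flat, and $Y'$ is compact and rationally connected. Both are projective, since they admit finite maps to a projective manifold.

By [C-W], there is a dense entire curve $\gamma:\mathbb C\to Y'$. After composing with the exponential, we may assume that the preimage of each nonempty open set is unbounded.

Put $M'=\mathbb C^q\times Y$. For nonempty open sets $U_1\subset M'$ and $U_2\subset Y'$, consider the entire curves $g$ in $M'$ for which $(g,\gamma)$ meets $U_1\times U_2$. They form an open subset of the completely metrizable space $\mathcal O(\mathbb C,M')$. We show that this subset is dense.

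In any connected complex manifold, the discs with dense image are dense among all holomorphic discs [F-W]. By this and Theorem 3.1, a given $g$ can be approximated on $\bar D_{R+1}$ by an entire curve $g_1$ with $g_1(w)\in U_1$ for some $w$. Choose $z$ with $|z|>R$ and $\gamma(z)\in U_2$. For large $p$, the curve
$$g_1\big(\zeta+(w-z)(\zeta/z)^p\big)$$
approximates $g$ on $\bar D_R$ and maps $z$ into $U_1$. This proves density. Baire's theorem now gives a dense entire curve in $M'\times Y'$, and its image in $M$ is dense.

Finally, let $M$ be compact and Ricci-flat, and let $E\subset M$ be analytic of codimension at least two. The same argument shows that the dense curves form a residual subset of $\mathcal O(\mathbb C,M)$. The curves with $g(\bar D_R)\cap E=\emptyset$ form an open set. This set is also dense: a generic small translation, in fiber coordinates along the graph, moves a closed disc off $E$, and Theorem 3.1 applies to the translated disc. A second application of Baire's theorem completes the proof. ∎

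## References

[A-F] A. Alarcón and F. Forstnerič, *Oka-1 manifolds*, arXiv:2303.15855.

[Be] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).

[B-L] G. Buzzard and S. Lu, *Algebraic surfaces holomorphically dominable by $\mathbb C^2$*, Invent. Math. 139 (2000).

[C] F. Campana, *Orbifolds, special varieties and classification theory*, Ann. Inst. Fourier 54 (2004).

[C-D-P] F. Campana, J.-P. Demailly and T. Peternell, *Rationally connected manifolds and semipositivity of the Ricci curvature*, London Math. Soc. Lecture Note Ser. 417 (2015).

[C-W] F. Campana and J. Winkelmann, *Dense entire curves in rationally connected manifolds*, Algebr. Geom. 10 (2023).

[C-G] K. Clancey and I. Gohberg, *Factorization of matrix functions and singular integral operators*, Birkhäuser, 1981.

[Dr] V. Drinfeld, *On the Grinberg–Kazhdan formal arc theorem*, arXiv:math/0203263.

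[D-G-X] Y.-H. Du, B. Guo and S.-Y. Xie, *Analytic construction of rational curves on Fano manifolds*, arXiv:2609.11612.

[F] F. Forstnerič, *Manifolds of holomorphic mappings from strongly pseudoconvex domains*, Asian J. Math. 11 (2007).

[F-W] F. Forstnerič and J. Winkelmann, *Holomorphic discs with dense images*, Math. Res. Lett. 12 (2005).

[H] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).

[K-L-V] L. Kamenova, S. Lu and M. Verbitsky, *Kobayashi pseudometric on hyperkähler manifolds*, J. London Math. Soc. 90 (2014).

[Ke] W. S. Kendall, *Nonnegative Ricci curvature and the Brownian coupling property*, Stochastics 19 (1986).

[Ko] S. Kobayashi, *Intrinsic distances, measures and geometric function theory*, Bull. Amer. Math. Soc. 82 (1976).

[L-S-W-Z] Y. Li, H. Sun, Z. Wang and X. Zhou, *Disc functionals and rational curves*, arXiv:2611.30833.

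[M-S] D. McDuff and D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., Amer. Math. Soc., 2012.

[N-T1] L. Ni and L.-F. Tam, *Plurisubharmonic functions and the Kähler-Ricci flow*, arXiv:math/0211218.

[N-T2] L. Ni and L.-F. Tam, *Plurisubharmonic functions and the structure of complete Kähler manifolds with nonnegative curvature*, J. Differential Geom. 64 (2003).

[O1] OpenAI, *Uniformization of complete Kähler manifolds with positive bisectional curvature*, preprint, github.com/openai/math, 2026.

[O2] OpenAI, *Canonical ampleness of compact hyperbolic Kähler manifolds*, preprint, github.com/openai/math, 2026.

[T] J.-C. Tougeron, *Idéaux de fonctions différentiables*, Springer, 1972.

[Y] S.-T. Yau, *Harmonic functions on complete Riemannian manifolds*, Comm. Pure Appl. Math. 28 (1975).

[Yo] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).

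[Z] S. Zhang, *Remark on Kobayashi's conjecture: a volume Schwarz lemma*, arXiv:2611.26524.
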